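\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Div}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Xr}{\mathcal{X}_{\mathrm{rad}}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\jn}{\langle\nabla\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\begin{document}

\title[The Gross--Pitaevskii equation on $\R^4$]{Monotonicity and large data scattering for the radial energy-critical Gross--Pitaevskii equation}
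\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the energy-critical Gross--Pitaevskii equation on $\R^4$:
\[ i\partial_t\psi=-\Delta\psi+(|\psi|^2-1)\psi,\qquad |\psi|\to1\ \text{ as }\ |x|\to\infty. \]
We prove that every radial solution of finite energy, however large, obeys global spacetime bounds and scatters. Moreover, the wave operators are homeomorphisms of the radial energy space.

The virial of this equation has no sign. In the first part of the paper we replace the virial identity by a monotonicity formula of higher order, built from a conservation law of the integrable one-dimensional equation. In the second part we combine this formula with the theory of the energy-critical NLS to obtain scattering.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the long-time behaviour of solutions to the Gross--Pitaevskii equation
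\begin{equation}\label{GP}
i\partial_t\psi=-\Delta\psi+(|\psi|^2-1)\psi,\qquad (t,x)\in\R\times\R^4,
\end{equation}
which is the Hamiltonian flow of the Ginzburg--Landau energy
\begin{equation}\label{energy}
E(\psi):=\int_{\R^4}e\,dx,\qquad e:=|\nabla\psi|^2+\tfrac12n^2,\qquad n:=|\psi|^2-1.
\end{equation}
The equation describes a superfluid of density $|\psi|^2$ that fills all of space. The constant $\psi\equiv1$ represents the fluid at rest, and the basic question is whether a disturbance of this state is eventually carried away as sound.

After multiplication by a unimodular constant, every function of finite energy has the form $\psi=1+u$, where $u=u_1+iu_2$ belongs to the real Hilbert space
\[
\X:=\{u\in\dot H^1(\R^4):u_1\in L^2(\R^4)\},\qquad \|u\|_\X^2:=\|\nabla u\|_{L^2}^2+2\|u_1\|_{L^2}^2;
\]
see \cite{Gerard,KOPV12}. We write $\Xr$ for the subspace of radial functions.

In four dimensions the cubic nonlinearity is energy-critical, so conservation of energy does not prevent concentration. G\'erard \cite{Gerard} constructed global solutions of small energy. The smallness assumption was removed by Killip, Oh, Pocovnicu, and Vi\c{s}an:

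\begin{theorem}[Global well-posedness, \cite{KOPV12}]\label{T:GWP}
For each $u_0\in\X$ there is a unique solution $\psi=1+u$ to \eqref{GP} with $u\in C(\R;\X)$ and $u(0)=u_0$. It conserves energy, and $u_0\mapsto u$ is continuous from $\X$ to $C(I;\X)$ for every compact interval $I$. Moreover,
\begin{equation}\label{local}
\|\nabla u\|_{L^3_{t,x}(I\times\R^4)}\le C(E)\qtq{whenever}|I|\le1.
\end{equation}
\end{theorem}

The bound \eqref{local} is the a priori estimate from which global existence is deduced in \cite{KOPV12}. On time intervals whose length depends only on $E$, the equation for $u$ is a small perturbation of $i\partial_tu+\Delta u=|u|^2u$, to which the theorem of Ryckman and Vi\c{s}an \cite{RV} applies. Over long times this comparison is of no use. The terms that it discards are linear and quadratic in $u$, and they change the dispersion relation. The correct linear model is
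\begin{equation}\label{lin}
i\partial_tv=-\Delta v+2\Re v,
\end{equation}
whose flow is an isometry of $\X$.

For small data, scattering to solutions of \eqref{lin} was proved by Gustafson, Nakanishi, and Tsai in dimensions $d\ge4$ \cite{GNT06} and, for localized data, in dimension three \cite{GNT09}. Guo, Hani, and Nakanishi \cite{GHN} treated small three-dimensional data in the energy space that are radial or have some angular regularity. Small-data results for the cubic-quintic equation with the same boundary condition can be found in \cite{KMV}.

Large data are another matter. At the end of the introduction to their work on the cubic-quintic NLS, Killip, Oh, Pocovnicu, and Vi\c{s}an \cite{KOPV17} single out two problems: to find substitutes for the virial identity, and to prove large data scattering in the presence of non-vanishing boundary conditions. Our main result solves the second problem for radial solutions of \eqref{GP}, by way of the first.

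\begin{theorem}\label{T:main}
Let $u_0\in\Xr$ and let $\psi=1+u$ be the corresponding solution to \eqref{GP}. Then
\begin{equation}\label{STB}
\int_\R\int_{\R^4}\Bigl[|\nabla\psi|^2+\tfrac12\bigl(|\psi|^2-1\bigr)^2\Bigr]^{3/2}dx\,dt\le C\bigl(E(\psi)\bigr).
\end{equation}
Moreover, there are unique solutions $v_\pm\in C(\R;\Xr)$ to \eqref{lin} such that
\begin{equation}\label{scatter}
\lim_{t\to\pm\infty}\|u(t)-v_\pm(t)\|_\X=0.
\end{equation}
These satisfy $\|v_\pm\|_\X^2=E(\psi)$.
\end{theorem}

There is no restriction on the size of the data, on their decay or regularity, or on the zeros of $\psi$. Some hypothesis such as symmetry is indispensable, because \eqref{GP} admits travelling waves of finite energy \cite{Chiron,Maris}. We know of no published scattering theorem for the Gross--Pitaevskii equation, in any dimension $d\ge2$, that covers all finite-energy data in a symmetry class.

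From Theorem~\ref{T:main} we obtain a complete scattering theory in the radial energy space, which is stable under perturbations that break the symmetry.

\begin{theorem}\label{T:wave}
The maps $u_0\mapsto v_\pm(0)$ are homeomorphisms of $\Xr$ onto itself. Moreover, there is an open subset of $\X$ containing $\Xr$ on which the integral in \eqref{STB} is finite and \eqref{scatter} holds for some solutions $v_\pm\in C(\R;\X)$ to \eqref{lin}.
\end{theorem}

In three dimensions, it is conjectured in \cite{GNT09} that the map from initial data to scattering states is defined, and is a homeomorphism, below the least energy of a travelling wave. Theorems~\ref{T:main} and~\ref{T:wave} establish the radial four-dimensional counterpart of this conjecture, with no threshold.

Let us explain the main obstacle. When the background vanishes, large data scattering rests on the virial identity or on the Morawetz identities that localize it \cite{LS}. For \eqref{GP}, the virial identity reads
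\[
\frac{d\ }{dt}\Im\int_{\R^4}\bar u\;x\cdot\nabla u\,dx=2\int_{\R^4}|\nabla u|^2+n|u|^2\,dx.
\]
The right-hand side is negative whenever $u$ is a wide enough depression of the density. In this respect the equation behaves like a focusing one, even though it has no radial soliton to mark a threshold.

We therefore abandon the momentum. For radial functions, \eqref{GP} is a geometric perturbation of the one-dimensional equation, which is completely integrable \cite{ZS} and so has further conserved densities. We take the next one that is odd under time reversal, renormalized for the background (cf.\ \cite{BGSS}), and integrate it against a power of $|x|$. For exactly one power, the terms quadratic in the mass current cancel. What remains has a sign: in every dimension $d\ge2$, smooth decaying radial solutions obey
\begin{equation}\label{mono}
\frac{d\ }{dt}\Im\int_{\R^d}|x|^{d-1}\Bigl[\bar\psi_r\psi_{rr}+\tfrac32n\bar\psi\psi_r\Bigr]dx
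\ \ge\ \frac{d-1}{6}\int_{\R^d}|x|^{d-2}\Bigl[|\Delta\psi|^2+n^2\Bigr]dx.
\end{equation}
This is proved in Section~\ref{S:mono}. The use of weighted higher conservation laws goes back to Kato's work on local smoothing \cite{Kato}, where the lower-order terms are treated as errors. Here every term must be accounted for.

The functional in \eqref{mono} involves more regularity and more decay than the energy provides, so it has to be truncated both in space and in frequency. In Section~\ref{S:ext} we show that the third moment of the energy density is bounded on average in time. This uses the hydrodynamic form of the equation at large radii; localized momenta in these variables were used in one dimension in \cite{BGS}. In Section~\ref{S:mean} we apply the monotonicity formula to a mollification of $\psi$ and estimate the resulting commutator in the manner of Constantin, E, and Titi \cite{CET}. The conclusion is that each Littlewood--Paley piece of the solution tends to zero in a time-averaged sense.

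Section~\ref{S:small} contains the perturbative theory, which needs no symmetry. It is based on the normal form transformation of \cite{GNT09}.

Section~\ref{S:STB} completes the proof. Since the equation is energy-critical, decay of each fixed frequency does not exclude concentration at ever smaller scales. To exclude it, we split the Duhamel formula into the distant and the recent past, as in \cite{Bourgain,Tao,DM}. The recent past is made harmless by \eqref{local} and the pigeonhole principle. The distant past is then too regular to concentrate.

We close by stating what we do not prove. Away from a neighbourhood of the radial data, scattering below the least energy of a travelling wave remains open. Also, the cancellation behind \eqref{mono} requires the nonlinearity to be exactly cubic, so our argument does not apply to the cubic-quintic equation with non-vanishing boundary conditions.

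\subsection{Notation}
We write $A\les B$ if $A\le CB$ for an absolute constant $C$. Subscripts indicate further dependence, and $\les_E$ means dependence on an upper bound for the energy. We abbreviate $\|\cdot\|_p=\|\cdot\|_{L^p(\R^4)}$ and $L^p(I)=L^p_{t,x}(I\times\R^4)$. The operators $P_M$, $M\in2^{\mathbb Z}$, are the usual Littlewood--Paley projections. Primes denote derivatives in $r=|x|$. Throughout, $\chi:\R\to[0,1]$ is smooth, equals $1$ on $(-\infty,1]$, and vanishes on $[2,\infty)$.

Since $2u_1=n-|u|^2$ and $\dot H^1\subset L^4$, we have $\|u\|_\X\les_E1$. Our basic spacetime norm is
\[
S(I):=\|\nabla u\|_{L^3(I)}+\|u_1\|_{L^3(I)}.
\]
By H\"older and Sobolev,
\begin{equation}\label{GN}
\|f\|_6^2\le\|f\|_4\|f\|_{12}\les\|f\|_4\|\nabla f\|_3.
\end{equation}
Together with \eqref{local}, this shows that for every interval $I$,
\begin{equation}\label{local2}
\|e\|_{L^{3/2}(I)}^{3/2}\les_ES(I)^3\les_E1+|I|.
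\end{equation}

We call a solution \emph{smooth} if $u_0\in H^m$ for every $m$. By \eqref{local} and the standard persistence of regularity argument, $u\in C(\R;H^m)$ for every $m$ in this case. Smooth data are dense in $\X$, and smooth radial data are dense in $\Xr$.

To diagonalize \eqref{lin}, let
\[
\jn:=\sqrt{2-\Delta},\qquad H:=|\nabla|\jn,\qquad \LL Y:=\jn^{-1}\Re Y+i|\nabla|^{-1}\Im Y.
\]
Then $\LL$ is a real-linear isometry of $L^2$ onto $\X$, and the solutions to \eqref{lin} are the functions $\LL e^{-itH}Y$ with $Y\in L^2$.

\begin{lemma}[Dispersive and Strichartz estimates, \cite{GNT06,GNT09}]\label{L:Str}
Uniformly in $M$,
\begin{equation}\label{disp}
\|e^{-itH}P_Mf\|_\infty\les|t|^{-2}\|f\|_1.
\end{equation}
Moreover, if $\partial_tY=-iHY+F$ on $I\ni t_0$, then
\begin{equation}\label{Str}
\|Y\|_{L^\infty_tL^2_x(I\times\R^4)}+\|Y\|_{L^3(I)}\les\|Y(t_0)\|_2+\|F\|_{L^{3/2}(I)}.
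\end{equation}
\end{lemma}

\section{A substitute for the virial identity}\label{S:mono}

In this section the dimension $d\ge2$ is arbitrary and $c:=d-1$. For a radial function $\psi$ we set
\[
n=|\psi|^2-1,\qquad j=\Im(\bar\psi\psi'),\qquad s=|\psi'|^2,\qquad k=\Im(\bar\psi'\psi'').
\]

\begin{lemma}[Local conservation laws]\label{L:laws}
Smooth radial solutions of the Gross--Pitaevskii equation on $\R^d$ satisfy
\begin{align}
\partial_tn&=-2r^{-c}(r^cj)',\label{nt}\\
\partial_tj&=\bigl(\tfrac12\Delta n-2s-n-\tfrac12n^2\bigr)'-\tfrac{2c}rs,\label{jt}\\
\partial_tk&=\bigl(\tfrac12\Delta s-2|\psi''|^2\bigr)'-\tfrac{2c}r|\psi''|^2+\tfrac{2c}{r^3}s-3n's.\label{kt}
\end{align}
\end{lemma}

\begin{proof}
If $\partial_t\psi=if$, then
\begin{equation}\label{variation}
\partial_tn=-2\Im(\bar\psi f),\quad \partial_tj=\Re(\bar\psi f'-\bar f\psi'),\quad \partial_tk=\Re(\bar\psi'f''-\bar f'\psi'').
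\end{equation}
Here $f=\psi''+\frac cr\psi'-n\psi$. Using $\Re(\bar\psi\psi'')=\frac12n''-s$ and $\Re(\bar\psi'\psi''')=\frac12s''-|\psi''|^2$, we find that the three summands contribute as follows:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccc}
f&\partial_tn&\partial_tj&\partial_tk\\\hline
\psi''&-2j'&(\frac12n''-2s)'&(\frac12s''-2|\psi''|^2)'\\
\frac cr\psi'&-\frac{2c}rj&(\frac c{2r}n')'-\frac{2c}rs&(\frac c{2r}s')'-\frac{2c}r|\psi''|^2+\frac{2c}{r^3}s\\
-n\psi&0&-(1+n)n'&-3n's
\end{array}
\]
Adding the rows proves the lemma.
\end{proof}

We will apply the monotonicity formula to approximate solutions, so we allow a forcing term. We write $n_\pm=\max(\pm n,0)$ and $\nu=r^{c-1}n$, and we introduce the fluxes
\begin{align*}
\BB_1&:=r^{2c}\bigl(\tfrac12\Delta s-2|\psi''|^2\bigr)-cr^{2c-1}s'-c(c+1)r^{2c-2}s,\\
\BB_2&:=r^{2c}\bigl(\tfrac12n\Delta n-2ns-j^2-\tfrac14(n')^2-\tfrac12n^2-\tfrac13n^3\bigr),\\
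\BB_3&:=r\nu_+\nu'-\tfrac{c-1}2\nu_+^2.
\end{align*}
These are locally Lipschitz and vanish at $r=0$.

\begin{proposition}[Monotonicity formula]\label{P:mono}
Let $\psi$ be a radial function, smooth in $x$ and $C^1$ in $t$, that solves $i\partial_t\psi=-\Delta\psi+n\psi+\EE$. Then for almost every $r>0$,
\begin{equation}\label{monoloc}
\partial_t\Bigl[r^{2c}\bigl(k+\tfrac32nj\bigr)\Bigr]\ge\tfrac c6\,r^{2c-1}\bigl(|\Delta\psi|^2+n^2\bigr)+\BB'+r^{2c}\mathcal R,
\end{equation}
where
\begin{align*}
\BB&:=\BB_1+\tfrac32\BB_2-\tfrac{3c}2\BB_3-r^{2c}\Re(\bar\psi'\EE'),\\
\mathcal R&:=2\Re(\bar\EE'\Delta\psi)+3j\Im(\bar\psi\EE)+\tfrac32n\Re(\bar\EE\psi'-\bar\psi\EE').
\end{align*}
\end{proposition}

\begin{proof}
Suppose first that $\EE=0$. As $|\Delta\psi|^2=|\psi''|^2+\frac crs'+\frac{c^2}{r^2}s$, equation \eqref{kt} can be rewritten as
\begin{equation}\label{k2}
r^{2c}\partial_tk=2c\,r^{2c-1}|\Delta\psi|^2-3r^{2c}n's+\BB_1'.
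\end{equation}
The weight $r^{2c}$ is chosen so that the following two terms are exact derivatives:
\[
r^{2c}j\,\partial_tn=-(r^{2c}j^2)'\qtq{and}r^{2c}n'\Delta n=\tfrac12\bigl(r^{2c}(n')^2\bigr)'.
\]
Using these relations, \eqref{jt}, and $\frac12\Delta n-s=\Re(\bar\psi\Delta\psi)$, we obtain
\begin{equation}\label{nj}
r^{2c}\partial_t(nj)=2c\,r^{2c-1}\bigl[-n\Re(\bar\psi\Delta\psi)+\tfrac12n^2+\tfrac13n^3\bigr]+2r^{2c}n's+\BB_2'.
\end{equation}
The term $r^{2c}n's$ has no sign and carries the largest weight. It cancels when we add $\frac32$ times \eqref{nj} to \eqref{k2}; this is the one-dimensional conservation law. Thus
\begin{equation}\label{exact}
\partial_t\Bigl[r^{2c}\bigl(k+\tfrac32nj\bigr)\Bigr]=2c\,r^{2c-1}\mathcal D+\bigl(\BB_1+\tfrac32\BB_2\bigr)',
\end{equation}
where
\[
\mathcal D:=|\Delta\psi|^2-\tfrac32n\Re(\bar\psi\Delta\psi)+\tfrac34n^2+\tfrac12n^3.
\]

We complete the square where $n<0$ and use $\Re(\bar\psi\Delta\psi)=\frac12\Delta n-s$ where $n>0$. This gives
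\[
\mathcal D=\bigl|\Delta\psi+\tfrac34n_-\psi\bigr|^2+\tfrac1{16}n_-^2(3+n_-)+\tfrac34n_+^2+\tfrac12n_+^3+\tfrac32n_+s-\tfrac34n_+\Delta n.
\]
As $|n_-\psi|\le|n|$, we have $|\Delta\psi|^2\le2|\Delta\psi+\frac34n_-\psi|^2+\frac98n^2$. Consequently,
\[
\mathcal D\ge\tfrac1{12}\bigl(|\Delta\psi|^2+n^2\bigr)-\tfrac34n_+\Delta n.
\]
For the last term, we use $\Delta n=r^{1-c}(\nu''+\frac{2-c}r\nu')$ to write
\[
-r^{2c-1}n_+\Delta n=-r\nu_+\nu''-(2-c)\nu_+\nu'=r\bigl((\nu_+)'\bigr)^2-\BB_3'\ge-\BB_3'.
\]
Inserting the last two displays into \eqref{exact} proves \eqref{monoloc} when $\EE=0$.

In general, we must add the contribution of $f=-\EE$ in \eqref{variation}. Its contribution to $r^{2c}\partial_tk$ is
\[
r^{2c}\Re(\bar\EE'\psi''-\bar\psi'\EE'')=2r^{2c}\Re(\bar\EE'\Delta\psi)-\bigl(r^{2c}\Re(\bar\psi'\EE')\bigr)',
\]
and its contribution to $\frac32\partial_t(nj)$ is the sum of the last two terms in $\mathcal R$.
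\end{proof}

Integrating \eqref{monoloc} in $r$ gives \eqref{mono}. For the rest of the paper, $d=4$ and $c=3$.

\section{Moments of the energy at large distances}\label{S:ext}

Truncating \eqref{monoloc} at radius $R$ produces an error comparable to $R^2$ times the energy in the annulus $|x|\sim R$. The goal of this section is to show that this error is small on average in time.

\begin{proposition}\label{P:ext}
There is $R_0=R_0(E)\ge1$ such that every smooth radial solution obeys
\[
\int_I\int_{|x|\le3R}|x|^3e\,dx\,dt\le C(R,E)+C(E)|I|
\]
for all $R\ge2R_0$ and all compact intervals $I$.
\end{proposition}

The proof uses two multipliers. The reason is that the source flow $\psi=1+i\eps|x|^{-2}$ is a static solution of the linearized equation away from the origin, and it decays too slowly to be compatible with the proposition. Our first multiplier annihilates this flow and controls the density. The second exploits the fact that a source cannot be sustained, because the excess mass in a ball is bounded by the energy.

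\begin{proof}
Radial symmetry gives $|u|\les\sqrt E/r$. We take $R_0$ so large that $|u|\le\frac1{10}$ for $r\ge R_0$. In this region we write $\psi=\sqrt\rho\,e^{i\theta}$ with $\rho=1+n$ and $|\theta|\les|u|$. Then
\[
j=\rho\theta',\qquad s=\rho(\theta')^2+\tfrac{(n')^2}{4\rho},\qquad e\sim(\theta')^2+(n')^2+n^2.
\]
The radial Sobolev inequality applied to $n$, and Hardy's inequality applied to $u$, give
\begin{equation}\label{extbounds}
|n|\les\sqrt E\,r^{-3/2}\quad\text{for $r\ge R_0$}\qtq{and}\int_{R_0}^\infty\tfrac{\theta^2}{r^2}\,r^3dr\les E.
\end{equation}
The phase obeys
\begin{equation}\label{thetat}
\partial_t\theta=\tfrac12\Delta\log\rho+\tfrac{(n')^2}{4\rho^2}-(\theta')^2-n.
\end{equation}
Let $\ell:=n-\log\rho=O(n^2)$. As $n\theta'=j-\theta'$, equations \eqref{jt} and \eqref{thetat} yield
\begin{equation}\label{pt}
\partial_t(n\theta')=\Bigl(\tfrac12\Delta\ell-2s+(\theta')^2-\tfrac{(n')^2}{4\rho^2}-\tfrac12n^2\Bigr)'-\tfrac6rs.
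\end{equation}

We define
\[
\omega:=\frac{r^3}{(1+r/R)^4},\qquad\zeta:=1-\chi(r/R_0),\qquad\Omega:=[2R_0,R^4],\qquad\delta:=\frac{1+\sqrt E}{\sqrt{R_0}}.
\]
Note that $|\omega^{(m)}|\les_m\omega/r^m$ and that $\omega\les_E1$ outside $\Omega$.

\smallskip
\textbf{Step 1: The density.} Let
\[
\varphi:=\frac{r^3}{3(1+r/R)^3}\,\zeta(r)\,\chi\bigl(R^{-3}\log r\bigr)\qtq{and}F_1:=\int\varphi\,n\,(r\theta'+2\theta)\,r^3dr.
\]
As $\varphi$ has compact support, $|F_1|\le C(R,E)$. On $\Omega$ we have $r\varphi'=\omega$ and $0\le\varphi\le r\omega$. Outside $\Omega$, since $\varphi\le R^3$, we have
\begin{equation}\label{outside}
|r\varphi'|+|r^2\varphi''|+|r^3\varphi'''|+\varphi|n|\les_E1.
\end{equation}

From \eqref{pt}, and from \eqref{nt} and \eqref{thetat}, respectively,
\begin{align*}
\frac{d\ }{dt}\int r\varphi\,n\theta'\,r^3dr&=\int\Bigl\{(r\varphi'+4\varphi)\Bigl[2s-(\theta')^2+\tfrac{(n')^2}{4\rho^2}+\tfrac12n^2-\tfrac12\Delta\ell\Bigr]-6\varphi s\Bigr\}r^3dr,\\
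\frac{d\ }{dt}\int\varphi\,n\theta\,r^3dr&=\int\Bigl\{\varphi\Bigl[(2\rho-n)(\theta')^2-n^2-\tfrac{(n')^2}{2\rho}+\tfrac{n(n')^2}{4\rho^2}\Bigr]+2\varphi'\rho\theta\theta'-\tfrac12\varphi'\ell'\Bigr\}r^3dr.
\end{align*}
We add twice the second identity to the first, and we add the integral of $(4\varphi r^2\theta^2)'$, which is zero. The result is
\begin{align*}
\frac{dF_1}{dt}=\int\Bigl\{&(r\varphi'+2\varphi)\bigl(\theta'+\tfrac2r\theta\bigr)^2+r\varphi'\Bigl[\tfrac12n^2+\bigl(\tfrac1{2\rho}+\tfrac1{4\rho^2}\bigr)(n')^2\Bigr]+\tfrac{\varphi(n')^2}{2\rho^2}\\
&+(2r\varphi'+4\varphi)\,n(\theta')^2+4\varphi'n\theta\theta'-\ell\,\Delta\bigl(\tfrac12r\varphi'+\varphi\bigr)\Bigr\}r^3dr.
\end{align*}
On $\Omega$, the terms on the first line are non-negative and those on the second line are $O(\delta\omega e)$, by \eqref{extbounds}. Outside $\Omega$, we discard $2\varphi(\theta'+\frac2r\theta)^2$ and $\varphi(n')^2/2\rho^2$, which are non-negative. The remaining terms there contribute $O_E(1)$, by \eqref{extbounds} and \eqref{outside}. Thus
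\begin{equation}\label{step1}
\int_\Omega\omega\bigl[n^2+(n')^2\bigr]r^3dr\le C\frac{dF_1}{dt}+C\delta\int_\Omega\omega e\,r^3dr+C(E),
\end{equation}
with $C$ an absolute constant.

\smallskip
\textbf{Step 2: The velocity.} Let
\[
q(r):=\int_0^rn(\sigma)\,\sigma^3d\sigma\qtq{and}Q:=r^{-4}q.
\]
Then $\partial_tq=-2r^3j$, $rQ'=n-4Q$, and $|Q|\les\sqrt E/r^2$. Hardy's inequality gives $\|Q\|_2\les\|n\|_2$. As $(1+r/R)^{-4}$ is decreasing, it also gives
\begin{equation}\label{Hardy}
\int_0^\infty\omega Q^2\,r^3dr=\int_0^\infty\frac{q^2\,dr}{r^2(1+r/R)^4}\le4\int_0^\infty\frac{(q')^2\,dr}{(1+r/R)^4}=4\int_0^\infty\omega n^2\,r^3dr.
\end{equation}
With $f:=\zeta\omega$, we define $F_2:=-\int fqj\,dr$. Since $r\omega\le R^4$, we have $|F_2|\les R^4E$. By \eqref{jt},
\[
\frac{dF_2}{dt}=\int\Bigl\{2fj^2+(rf'Q+fn)\bigl(\tfrac12\Delta n-2s-n-\tfrac12n^2\bigr)+6fQs\Bigr\}r^3dr.
\]
We integrate by parts once in the term containing $\Delta n$. As
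\[
|(rf'Q+fn)'|\les\omega\bigl(|Q|+|n|+|n'|\bigr),
\]
every term in the integrand other than the first is then bounded by a multiple of
\[
\omega\bigl[n^2+(n')^2+Q^2+(|n|+|Q|)e\bigr].
\]
Using \eqref{Hardy} and the pointwise bounds on $n$ and $Q$, we deduce that
\begin{equation}\label{step2}
\int_\Omega\omega(\theta')^2r^3dr\le C\frac{dF_2}{dt}+C\int_\Omega\omega\bigl[n^2+(n')^2+\delta e\bigr]r^3dr+C(E).
\end{equation}

\smallskip
Now add a large absolute multiple of \eqref{step1} to \eqref{step2}. If $R_0(E)$ is large enough, the terms containing $\delta$ can be absorbed into the left-hand side. Integrating in time gives
\[
\int_I\int_\Omega\omega e\,r^3dr\,dt\le C(R,E)+C(E)|I|.
\]
The proposition follows, since $\omega\les_E1$ outside $\Omega$ and $\omega\gtrsim r^3$ for $r\le3R$.
\end{proof}

\section{Decay in the mean}\label{S:mean}

Throughout this section, $\psi$ is a smooth radial solution. Fix a non-negative radial function $m\in C_c^\infty(\{|x|<1\})$ with $\int m=1$. For $N\ge1$, we set $m_N(x)=N^4m(Nx)$ and
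\[
\Psi:=\psi*m_N,\qquad\tilde n:=|\Psi|^2-1,\qquad g(x):=\Bigl(N^4\int_{|y-x|\le1/N}e(y)\,dy\Bigr)^{1/2}.
\]
With $f(z)=(|z|^2-1)z$, the mollified function solves
\[
i\partial_t\Psi=-\Delta\Psi+\tilde n\Psi+\EE,\qquad\EE:=f(\psi)*m_N-f(\Psi).
\]

\begin{lemma}\label{L:moll}
The following pointwise bounds hold:
\begin{gather}
g\les_E\min\bigl(N^2,\ Nr^{-1},\ N^{1/2}r^{-3/2}\bigr),\label{g}\\
|\Psi|\les_E1+\tfrac1r,\qquad|\tilde n|\les_Eg,\qquad|\nabla^l\Psi|\les_lN^{l-1}g\quad\text{for $l\ge1$},\label{Psi}\\
|\EE|+N^{-1}|\nabla\EE|\les_E\bigl(1+\tfrac1r\bigr)N^{-2}g^2.\label{err}
\end{gather}
\end{lemma}

\begin{proof}
Let $B$ be the ball of radius $1/N$ about $x$. There are $\gtrsim(1+Nr)^3$ disjoint rotated copies of $B$, and all of them carry the same energy. Hence $g^2\les N^4E(1+Nr)^{-3}$, which implies \eqref{g}.

The first bound in \eqref{Psi} holds because $\Psi-1$ is radial and $\|\nabla\Psi\|_2^2\le E$. The third follows from the Cauchy--Schwarz inequality. Next, the Sobolev--Poincar\'e inequality gives
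\begin{equation}\label{SP}
\Bigl(N^4\int_B|\psi(y)-\Psi(x)|^3dy\Bigr)^{1/3}\les N^{-1}g(x).
\end{equation}
As
\[
\tilde n(x)=\int m_N(x-y)\bigl[n(y)-|\psi(y)-\Psi(x)|^2\bigr]dy,
\]
we obtain $|\tilde n|\les g+N^{-2}g^2\les_Eg$.

To prove \eqref{err}, consider the Taylor remainder
\[
T(x,y):=f(\psi(y))-f(\Psi(x))-Df(\Psi(x))\bigl[\psi(y)-\Psi(x)\bigr].
\]
Since $\int m_N=1$ and $\int\nabla m_N=0$, we have
\[
\EE(x)=\int m_N(x-y)T(x,y)\,dy\qtq{and}\nabla\EE(x)=\int(\nabla m_N)(x-y)T(x,y)\,dy.
\]
By \eqref{SP}, the left-hand side of \eqref{err} is $\les|\Psi|(g/N)^2+(g/N)^3$. It remains to note that $g/N\les_E1/r$.
\end{proof}

\begin{proposition}[Truncated Morawetz inequality]\label{P:Mor}
For $N\ge2R_0$ and $|I|\ge1$,
\[
\int_I\int_{|x|\le N^3}|x|^2\bigl(|\Delta\Psi|^2+\tilde n^2\bigr)dx\,dt\le C(N,E)+C(E)N^{-1/2}|I|.
\]
\end{proposition}

\begin{proof}
Let $R=N^3$. We apply Proposition~\ref{P:mono} to $\Psi$, multiply \eqref{monoloc} by $\chi(r/R)$, and integrate in $r$. This produces the time derivative of
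\[
F:=\int\chi(r/R)\Im\bigl(\bar\Psi'\Psi''+\tfrac32\tilde n\bar\Psi\Psi'\bigr)r^6dr,
\]
and Lemma~\ref{L:moll} shows that $|F|\le C(N,E)$.

We first estimate the flux. On $[R,2R]$ we have $|\Psi|+g\les_E1$. Every term of $\BB$ is at least quadratic in $\tilde n$ and the derivatives of $\Psi$ and $\EE$, and inspection using Lemma~\ref{L:moll} gives $|\BB|\les_ER^6N^2g^2$ there. Thus
\[
\Bigl|\int\chi(r/R)\,\BB'\,dr\Bigr|\les_E\frac{N^2}R\int_R^{2R}r^3g^2\,r^3dr,\qtq{where}\frac{N^2}R=\frac1N.
\]

We turn to $\mathcal R$. For its first term we write
\[
2r^6|\EE'||\Delta\Psi|\le\tfrac14r^5|\Delta\Psi|^2+4r^7|\EE'|^2.
\]
The first summand is absorbed by the main term in \eqref{monoloc}, whose coefficient is $\frac c6=\frac12$. All that is left is controlled by the following consequences of Lemma~\ref{L:moll}:
\begin{align*}
r^7|\EE'|^2&\les_E(1+r)^2r^5N^{-2}g^4&&\les_EN^{-1}(1+r)^2r^2g^2,\\
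r^6\bigl(|\Psi|^2+|\tilde n|\bigr)|\Psi'||\EE|&\les_E(1+r)^3r^3N^{-2}g^3&&\les_EN^{-1}(1+r)^3r^2g^2,\\
r^6|\tilde n||\Psi||\EE'|&\les_E(1+r)^2r^4N^{-1}g^3&&\les_EN^{-1/2}(1+r)^3r^2g^2.
\end{align*}
Collecting these estimates and integrating in time, we obtain
\[
\int_I\int_{|x|\le R}|x|^2\bigl(|\Delta\Psi|^2+\tilde n^2\bigr)dx\,dt\le C(N,E)+\frac{C(E)}{N^{1/2}}\int_I\int_{|x|\le2R}\bigl(|x|^3+|x|^{-1}\bigr)g^2\,dx\,dt.
\]

By Proposition~\ref{P:ext} and the conservation of energy, the part of the last integral with $|x|\ge1$ is at most $C(R,E)+C(E)|I|$. The part with $|x|\le1$ is where the criticality of the equation is felt. As $|x|^{-1}\in L^3_{\mathrm{loc}}(\R^4)$, H\"older's inequality and \eqref{local2} give
\[
\int_I\int_{|x|\le1}|x|^{-1}g^2\,dx\,dt\les\int_I\|e(t)\|_{3/2}\,dt\les_E|I|.
\]
This completes the proof.
\end{proof}

\begin{corollary}\label{C:mean}
Given $M\in2^{\mathbb Z}$ and $\mu>0$, there is $T=T(E,M,\mu)$ such that
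\[
\frac1{|I|}\int_I\|P_Mu(t)\|_\infty+\|P_Mn(t)\|_\infty\,dt\le\mu\qtq{whenever}|I|\ge T.
\]
\end{corollary}

\begin{proof}
We have $\|\psi-\Psi\|_2\les_EN^{-1}$, and so $\|n-\tilde n\|_{L^2+L^{4/3}}\les_EN^{-1}$. By Bernstein's inequality, we may therefore replace $u$ and $n$ by $\Psi-1$ and $\tilde n$, at a cost of $C(E,M)N^{-1}$.

Both $P_M(\Psi-1)$ and $P_M\tilde n$ have the form $K*h$, where $K$ is a Schwartz function depending only on $M$, and $h=\Delta\Psi$ or $h=\tilde n$. As $|x|^{-1}\in L^2_{\mathrm{loc}}(\R^4)$,
\[
\|K*h\|_\infty\les_M\bigl\||x|h\bigr\|_{L^2(|x|\le N^3)}+\|h\|_{L^\infty(|x|\ge N^3)}.
\]
The last term is $\les_EN^{-3}$ by Lemma~\ref{L:moll}. By Proposition~\ref{P:Mor}, the average in question is thus at most
\[
C(E,M)N^{-1/4}+C(E,M,N)|I|^{-1/2}.
\]
Choose $N$ large and then $T$ large.
\end{proof}

\section{Normal form, wave operators, and perturbation theory}\label{S:small}

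No symmetry is assumed in this section. Following \cite{GNT09}, we introduce the unknown
\begin{equation}\label{Z}
Z:=\jn^{-1}(n-\Delta u_1)+i|\nabla|u_2,\qtq{so that}u=\LL Z-\jn^{-2}|u|^2.
\end{equation}
Note that $\|Z\|_2\les_E1$. In terms of real and imaginary parts, \eqref{GP} reads
\begin{equation}\label{real}
\partial_tu_1=-\Delta u_2+nu_2,\qquad\partial_tu_2=-(n-\Delta u_1)-nu_1.
\end{equation}
Combining this with $\partial_tn=-2\Div(\nabla u_2+u_1\nabla u_2-u_2\nabla u_1)$, we find that
\begin{equation}\label{Zeq}
\partial_tZ=-iHZ+\NN(u),
\end{equation}
where
\[
\NN(u):=-\jn^{-1}\Div\bigl[4u_1\nabla u_2+\nabla(|u|^2u_2)\bigr]-i|\nabla|\bigl[2u_1^2+|u|^2u_1\bigr].
\]
This computation is valid for smooth solutions, and it extends to all solutions by Theorem~\ref{T:GWP}.

The nonlinearity $\NN(u)$ is a finite sum of Mikhlin multipliers applied to terms of the form $u_1\partial u_b$ and $u_au_b\partial u_{b'}$, with $a,b,b'\in\{1,2\}$. Using \eqref{GN}, we obtain
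\begin{equation}\label{Nbounds}
\|\NN(u)\|_{L^{3/2}(I)}\les_ES(I)^2\qtq{and}\sup_M\|P_M\NN(u(t))\|_1\les_E1.
\end{equation}
We will also use that
\begin{equation}\label{Holder}
\|u_1(t)-u_1(t')\|_3\les_E|t-t'|^{1/6}.
\end{equation}
This holds because $u_1$ is bounded in $H^1$, $\partial_tu_1$ is bounded in $H^{-1}$ by \eqref{real}, and $H^{2/3}\subset L^3$.

\begin{proposition}[Scattering and wave operators]\label{P:wave}
Let $\mathcal O$ be the set of $u_0\in\X$ for which $S([0,\infty))<\infty$. For each $u_0\in\mathcal O$ there is a unique solution $v_+\in C(\R;\X)$ to \eqref{lin} that obeys \eqref{scatter} as $t\to+\infty$, and $\|v_+\|_\X^2=E(\psi)$. Moreover, $\mathcal O$ is open and $u_0\mapsto v_+(0)$ is a homeomorphism of $\mathcal O$ onto $\X$.
\end{proposition}

\begin{proof}
Let $u_0\in\mathcal O$. By \eqref{Str} and \eqref{Nbounds}, $e^{itH}Z(t)$ converges in $L^2$ to some $Z_+$ as $t\to\infty$. We set $v_+=\LL e^{-itH}Z_+$.

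Every solution to \eqref{lin} tends to zero in $L^4$, by \eqref{disp}, Sobolev embedding, and density. As $u_2=\Im\LL Z$, it follows that $\|u_2(t)\|_4\to0$. From \eqref{Holder} and $u_1\in L^3([0,\infty))$ we also get $\|u_1(t)\|_3\to0$. Thus
\[
\bigl\|\jn^{-2}|u|^2\bigr\|_\X=\bigl\|\jn^{-1}|u|^2\bigr\|_2\les\|u_1\|_3^2+\|u_2\|_4^2\to0,
\]
and \eqref{scatter} follows from \eqref{Z}. In particular, $\|u(t)\|_4\to0$, so that $E(\psi)=\|v_+\|_\X^2$. Uniqueness of $v_+$ holds because the linear flow is an isometry.

For the remaining assertions we use the norm
\[
\|u\|_{\W(J)}:=\|u\|_{L^\infty_tL^4_x(J\times\R^4)}+\|\nabla u\|_{L^3(J)}+\|u_1\|_{L^3(J)},
\]
which controls the $L^6(J)$ norm by \eqref{GN}. For $J=[T,T']$ and $t_0=T$, or for $J=[T,\infty)$ and $t_0\in\{T,\infty\}$, let
\[
\TT_{t_0}(u)(t):=\LL\int_{t_0}^te^{-i(t-t')H}\NN(u(t'))\,dt'-\jn^{-2}|u(t)|^2.
\]
We have $\|\LL Y\|_{\W(J)}\les\|Y\|_{L^\infty_tL^2_x}+\|Y\|_{L^3(J)}$. Hence \eqref{Str} and H\"older's inequality provide an absolute constant $\delta>0$ such that
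\begin{equation}\label{contr}
\|\TT_{t_0}(u)-\TT_{t_0}(\tilde u)\|_{\W(J)}+\|\TT_{t_0}(u)-\TT_{t_0}(\tilde u)\|_{L^\infty_t\X}\le\tfrac12\|u-\tilde u\|_{\W(J)}
\end{equation}
whenever $\|u\|_{\W(J)},\|\tilde u\|_{\W(J)}\le\delta$. Every solution satisfies
\begin{equation}\label{fromT}
u=\LL e^{-i(t-T)H}Z(T)+\TT_T(u).
\end{equation}
If $u_0\in\mathcal O$, then in addition $u=v_++\TT_\infty(u)$ and $\|u\|_{\W([T,\infty))}\to0$ as $T\to\infty$.

\emph{Openness and continuity.} Given $u_0\in\mathcal O$, choose $T$ so large that $\|u(T)\|_4$ and the $\W([T,\infty))$ norm of the first term on the right of \eqref{fromT} are less than $\delta/4$. By Theorem~\ref{T:GWP}, the same is true of every solution $\tilde u$ with nearby initial data. A continuity argument based on \eqref{contr} then gives $\|\tilde u\|_{\W([T,\infty))}\le\delta/2$, so $\tilde u(0)\in\mathcal O$. By \eqref{contr} again, $\|u-\tilde u\|_{L^\infty_t([T,\infty);\X)}\les\|Z(T)-\tilde Z(T)\|_2$. Letting $t\to\infty$ shows that $v_+$ depends continuously on $u_0$.

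\emph{Bijectivity.} Two solutions with the same $v_+$ coincide for large times by \eqref{contr}, and hence for all times. Conversely, let $v$ solve \eqref{lin} and choose $T$ with $\|v\|_{\W([T,\infty))}<\delta/4$. By \eqref{contr}, the equation $u=v+\TT_\infty(u)$ has a solution $u\in C([T,\infty);\X)$ with $\|u\|_{\W([T,\infty))}\le\delta/2$. This function also satisfies \eqref{fromT}, with $Z$ defined by \eqref{Z}. Let $1+\tilde u$ be the solution to \eqref{GP} with $\tilde u(T)=u(T)$. As long as $\|\tilde u\|_{\W([T,T'])}\le\delta$, the estimate \eqref{contr} forces $\tilde u=u$ on $[T,T']$. By continuity, $\tilde u=u$ on $[T,\infty)$. Thus $\tilde u(0)\in\mathcal O$ and its scattering state is $v$.

Finally, the same $T$ works for all linear solutions near $v$, and \eqref{contr} shows that $u(T)$ depends continuously on $v$. By Theorem~\ref{T:GWP}, so does $\tilde u(0)$.
\end{proof}

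The next lemma converts smallness of the free evolution into a bound on the solution. The hypothesis on $u_1$ is used to invert the transformation $u\mapsto Z$, which is not injective on all of $\X$.

\begin{lemma}\label{L:boot}
There are an absolute constant $c_0>0$ and $\eta_0=\eta_0(E)>0$ with the following property. Let $J=[t_*,t_1)$, where $t_1\le\infty$, and suppose that a smooth solution obeys
\[
\|u_1(t_*)\|_3\le\tfrac12c_0\qtq{and}\bigl\|e^{-i(t-t_*)H}Z(t_*)\bigr\|_{L^3(J)}\le\eta_0.
\]
Then $S(J)\les_E1$.
\end{lemma}

\begin{proof}
At each time, \eqref{Z} and \eqref{GN} give $\|\nabla u_2\|_3+\|u_2^2\|_3\les_E\|Z\|_3$. By Sobolev embedding,
\[
\|\jn^{-1}u_1^2\|_3\les\|u_1^2\|_{12/5}\le\|u_1\|_3\|u_1\|_{12}\les\|u_1\|_3\|\jn u_1\|_3.
\]
As $\jn u_1=\Re Z-\jn^{-1}|u|^2$, there is therefore an absolute constant $c_0$ such that
\begin{equation}\label{invert}
\|u_1(t)\|_3\le c_0\quad\Longrightarrow\quad\|u_1(t)\|_3+\|\nabla u(t)\|_3\les_E\|Z(t)\|_3.
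\end{equation}

Let $t\in J$ be such that $\|u_1\|_3\le c_0$ throughout $[t_*,t]$ and $\|Z\|_{L^3([t_*,t])}\le2\eta_0$. We claim that both inequalities are strict if $\eta_0$ is small. Indeed, \eqref{invert} gives $S([t_*,t])\les_E\eta_0$, and then \eqref{Str} and \eqref{Nbounds} give
\[
\|Z\|_{L^3([t_*,t])}\le\eta_0+C(E)\eta_0^2<2\eta_0.
\]
If $\|u_1\|_3$ attained the value $c_0$, then by \eqref{Holder} it would exceed $c_0/2$ on a subinterval of $[t_*,t]$ of length $\gtrsim_E1$. This contradicts $S([t_*,t])\les_E\eta_0$ when $\eta_0$ is small. The lemma follows by continuity.
\end{proof}

\section{Global spacetime bounds}\label{S:STB}

We need one more linear estimate. It reflects the wider range of Strichartz estimates available for radial functions, which is also the basis of \cite{GHN}.

\begin{lemma}\label{L:rad}
Let $Y(t)=e^{-itH}Y(0)$, with $Y(0)\in L^2$ radial. For every interval $J$,
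\[
\|P_MY\|_{L^3(J)}\les\min(M,M^{-1})^{2/15}\,\|Y(0)\|_2^{14/15}\,\|P_MY\|_{L^\infty(J)}^{1/15}.
\]
\end{lemma}

\begin{proof}
We may assume that $\|Y(0)\|_2=1$. In polar coordinates,
\[
P_MY(t,r)=\int_0^\infty e^{-itH(\lambda)}\,\widehat{P_MY}(0,\lambda)\,\mathcal J(r\lambda)\,\lambda^3d\lambda,
\]
where $|\mathcal J(y)|\les(1+y)^{-3/2}$ and $H(\lambda)=\lambda\sqrt{2+\lambda^2}$. Note that $H'(\lambda)\sim1+\lambda$. The Cauchy--Schwarz inequality and Plancherel's theorem in $t$ give, respectively,
\[
\|P_MY(\cdot,r)\|_{L^\infty_t}\les\frac{M^2}{(1+Mr)^{3/2}}\qtq{and}\|P_MY(\cdot,r)\|_{L^2_t}\les\frac{M^{3/2}(1+M)^{-1/2}}{(1+Mr)^{3/2}}.
\]
We interpolate and integrate in $x$ to get $\|P_MY\|_{L^p(\R)}\les M^{2-5/p}(1+M)^{-1/p}$ for $p>8/3$. When $p=14/5$, this is $\les\min(M,M^{-1})^{1/7}$. The lemma now follows from H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
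By \eqref{local2}, Proposition~\ref{P:wave}, and the time-reversal symmetry $\psi(t)\mapsto\bar\psi(-t)$, it suffices to show that $S([0,\infty))\les_E1$. By Theorem~\ref{T:GWP} and weak lower semicontinuity of the norms, we may assume that the solution is smooth.

Let $\eta>0$ be a small absolute multiple of the constant $\eta_0(E)$ from Lemma~\ref{L:boot}, and let $Y_0(t):=e^{-itH}Z(0)$. By \eqref{Str}, we can divide $[0,\infty)$ into $O_E(1)$ intervals $[t_0,t_1)$ on each of which
\[
\|Y_0\|_{L^3([t_0,t_1))}\le\eta.
\]
We will find $T=T(E)$ with the following property: if $t_1>t_0+T$, then the hypotheses of Lemma~\ref{L:boot} hold for some $t_*\in[t_0,t_0+T]$. Together with \eqref{local2}, this gives $S([t_0,t_1))\les_E1$ in all cases and so proves the theorem.

\smallskip
\textbf{The choice of $t_*$.} Let $0<\eps\le1$ and $T\ge2$. By Fubini's theorem, \eqref{Nbounds}, and \eqref{local2},
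\[
\frac1{T-1}\int_{t_0+1}^{t_0+T}\|\NN(u)\|_{L^{3/2}([t-\eps,t])}^{3/2}\,dt\les_E\eps.
\]
We fix $\eps=\eps(E)$ so that this average is at most $\frac14\eta^{3/2}$.

Let $\tau\ge1$, $K\in2^{\mathbb N}$, and $\mu>0$ be parameters. They will be fixed below, in this order, depending only on $E$. By Corollary~\ref{C:mean} and Chebyshev's inequality, if $T=T(E,K,\mu)$ is large enough, there is $t_*\in[t_0+1,t_0+T]$ such that
\begin{gather}
\|\NN(u)\|_{L^{3/2}([t_*-\eps,t_*])}\le\eta,\label{recent}\\
\sum_{K^{-1}\le M\le K}\|P_Mu(t_*)\|_\infty+\|P_Mn(t_*)\|_\infty\le\mu.\label{quiet}
\end{gather}

\smallskip
\textbf{The free evolution from time $t_*$.} For $t\ge t_*$, Duhamel's formula gives
\[
Y(t):=e^{-i(t-t_*)H}Z(t_*)=Y_0(t)+Y_1(t)+Y_2(t),
\]
where
\[
Y_1(t):=\int_0^{t_*-\eps}e^{-i(t-t')H}\NN(u(t'))\,dt',\qquad Y_2(t):=\int_{t_*-\eps}^{t_*}e^{-i(t-t')H}\NN(u(t'))\,dt'.
\]
These are all radial solutions of the free equation. By \eqref{Str} and \eqref{recent},
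\begin{equation}\label{Y2}
\|Y_2(t_*)\|_2+\|Y_2\|_{L^3([t_*,\infty))}\les\eta.
\end{equation}
Hence $\|Y_1(t_*)\|_2\les_E1$. By \eqref{disp} and \eqref{Nbounds},
\begin{equation}\label{Y1}
\|P_MY_1(t)\|_\infty\les_E(t-t_*+\eps)^{-1}\qquad\text{uniformly in $M$.}
\end{equation}

For late times, we sum the estimate of Lemma~\ref{L:rad} over all $M$ to obtain
\[
\|Y_1\|_{L^3([t_*+\tau,\infty))}\les_E\tau^{-1/15}.
\]
We fix $\tau$ so that this norm is at most $\eta$.

For the remaining times, let $\Pi:=\sum_{K^{-1}\le M\le K}P_M$. This operator is bounded on $L^3$, uniformly in $K$. Lemma~\ref{L:rad} and \eqref{Y1} give
\[
\|(1-\Pi)Y_1\|_{L^3([t_*,\infty))}\les_E\eps^{-1/15}K^{-2/15}.
\]
Moreover, Bernstein's inequality and the $H^1$ bound on $u_1$ give $\|(1-\Pi)u_1(t_*)\|_3\les_EK^{-1/3}$. We fix $K$ so that these two norms are at most $\eta$ and $c_0/4$, respectively.

It remains to treat the intermediate frequencies. The multipliers $e^{-itH}$, $\jn^{-1}$, $\Delta$, and $|\nabla|$ are smooth away from the origin. Therefore \eqref{Z} and \eqref{quiet} imply
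\[
\|P_MY\|_{L^\infty([t_*,t_*+\tau])}\le C(K,\tau)\mu\qtq{for}K^{-1}\le M\le K.
\]
Using Lemma~\ref{L:rad} for $Y$, and interpolating between $L^2$ and $L^\infty$ for $u_1$, we get
\[
\|\Pi Y\|_{L^3([t_*,t_*+\tau])}\le C(E,K,\tau)\mu^{1/15}\qtq{and}\|\Pi u_1(t_*)\|_3\les_E\mu^{1/3}.
\]
We fix $\mu$ so that these norms are also at most $\eta$ and $c_0/4$, respectively.

We now write $Y=Y_0+Y_1+Y_2$ for $t\ge t_*+\tau$, and
\[
Y=\Pi Y+(1-\Pi)(Y_0+Y_1+Y_2)\qtq{for}t_*\le t\le t_*+\tau.
\]
The preceding estimates and \eqref{Y2} yield
\[
\|Y\|_{L^3([t_*,t_1))}\les\eta\qtq{and}\|u_1(t_*)\|_3\le\tfrac12c_0,
\]
with an absolute implicit constant. These are the hypotheses of Lemma~\ref{L:boot}, provided $\eta$ is a sufficiently small multiple of $\eta_0$. The proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:wave}]
Theorem~\ref{T:main} and its proof show that $\Xr\subset\mathcal O$. The homeomorphism in Proposition~\ref{P:wave} commutes with rotations and is injective, so $u_0\in\mathcal O$ is radial if and only if $v_+$ is radial. It therefore restricts to a homeomorphism of $\Xr$ onto itself. The statement about $v_-$ follows by time reversal. For the open set in the theorem we may take $\{u_0\in\X:u_0\in\mathcal O\text{ and }\bar u_0\in\mathcal O\}$.
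\end{proof}

\begin{thebibliography}{99}

\bibitem{BGSS} F. B\'ethuel, P. Gravejat, J.-C. Saut, and D. Smets,
\emph{On the Korteweg--de Vries long-wave approximation of the Gross--Pitaevskii equation I.}
Int. Math. Res. Not. (2009), no. 14, 2700--2748.

\bibitem{BGS} F. B\'ethuel, P. Gravejat, and D. Smets,
\emph{Stability in the energy space for chains of solitons of the one-dimensional Gross--Pitaevskii equation.}
Ann. Inst. Fourier \textbf{64} (2014), 19--70.

\bibitem{Bourgain} J. Bourgain,
\emph{Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case.}
J. Amer. Math. Soc. \textbf{12} (1999), 145--171.

\bibitem{Chiron} D. Chiron,
\emph{Travelling waves for the Gross--Pitaevskii equation in dimension larger than two.}
Nonlinear Anal. \textbf{58} (2004), 175--204.

\bibitem{CET} P. Constantin, W. E, and E. S. Titi,
\emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation.}
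Comm. Math. Phys. \textbf{165} (1994), 207--209.

\bibitem{DM} B. Dodson and J. Murphy,
\emph{A new proof of scattering below the ground state for the 3D radial focusing cubic NLS.}
Proc. Amer. Math. Soc. \textbf{145} (2017), 4859--4867.

\bibitem{Gerard} P. G\'erard,
\emph{The Cauchy problem for the Gross--Pitaevskii equation.}
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{23} (2006), 765--779.

\bibitem{GHN} Z. Guo, Z. Hani, and K. Nakanishi,
\emph{Scattering for the 3D Gross--Pitaevskii equation.}
Comm. Math. Phys. \textbf{359} (2018), 265--295.

\bibitem{GNT06} S. Gustafson, K. Nakanishi, and T.-P. Tsai,
\emph{Scattering for the Gross--Pitaevskii equation.}
Math. Res. Lett. \textbf{13} (2006), 273--285.

\bibitem{GNT09} S. Gustafson, K. Nakanishi, and T.-P. Tsai,
\emph{Scattering theory for the Gross--Pitaevskii equation in three dimensions.}
Commun. Contemp. Math. \textbf{11} (2009), 657--707.

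\bibitem{Kato} T. Kato,
\emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation.}
Studies in applied mathematics, 93--128, Adv. Math. Suppl. Stud. \textbf{8}, Academic Press, New York, 1983.

\bibitem{KMV} R. Killip, J. Murphy, and M. Vi\c{s}an,
\emph{The initial-value problem for the cubic-quintic NLS with nonvanishing boundary conditions.}
SIAM J. Math. Anal. \textbf{50} (2018), 2681--2739.

\bibitem{KOPV12} R. Killip, T. Oh, O. Pocovnicu, and M. Vi\c{s}an,
\emph{Global well-posedness of the Gross--Pitaevskii and cubic-quintic nonlinear Schr\"odinger equations with non-vanishing boundary conditions.}
Math. Res. Lett. \textbf{19} (2012), 969--986.

\bibitem{KOPV17} R. Killip, T. Oh, O. Pocovnicu, and M. Vi\c{s}an,
\emph{Solitons and scattering for the cubic-quintic nonlinear Schr\"odinger equation on $\R^3$.}
Arch. Ration. Mech. Anal. \textbf{225} (2017), 469--548.

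\bibitem{LS} J. E. Lin and W. A. Strauss,
\emph{Decay and scattering of solutions of a nonlinear Schr\"odinger equation.}
J. Funct. Anal. \textbf{30} (1978), 245--263.

\bibitem{Maris} M. Mari\c{s},
\emph{Traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity.}
Ann. of Math. (2) \textbf{178} (2013), 107--182.

\bibitem{RV} E. Ryckman and M. Vi\c{s}an,
\emph{Global well-posedness and scattering for the defocusing energy-critical nonlinear Schr\"odinger equation in $\R^{1+4}$.}
Amer. J. Math. \textbf{129} (2007), 1--60.

\bibitem{Tao} T. Tao,
\emph{On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation.}
Dyn. Partial Differ. Equ. \textbf{1} (2004), 1--48.

\bibitem{ZS} V. E. Zakharov and A. B. Shabat,
\emph{Interaction between solitons in a stable medium.}
Sov. Phys. JETP \textbf{37} (1973), 823--828.

\end{thebibliography}
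\end{document}
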